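\documentclass{amsart}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\tq}{\widetilde q}
\newcommand{\trho}{\widetilde\rho}
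\newcommand{\tj}{\widetilde\jmath}

\begin{document}

\title[Stable Blow-Up for the Inhomogeneous DNLS Equation]{Stable Blow-Up for the Derivative Non-Linear Schr\"odinger Equation in an Inhomogeneous Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derivative nonlinear Schr\"odinger equation (DNLS) is globally well-posed for data of any size. We show that this property is lost as soon as the dispersion depends on position. For the equation $iu_t+(\beta u_x)_x+i|u|^2u_x=0$, with $\beta>0$ smooth and $\beta'$ compactly supported, all solutions are global if and only if $\beta$ is constant. Otherwise an open set of data blows up in finite time, and the sharp mass threshold is $2\pi\min\beta$. Below twice this mass we describe every singularity. It forms at a single point $x_*$, its profile is the standing soliton of DNLS, and its width is $\frac{\pi}{2}\beta'(x_*)(T-t)+o(T-t)$. The proof uses an eigenvalue and a norming constant of the Kaup--Newell spectral problem as coordinates for the perturbed flow.
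\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the formation of singularities for the derivative nonlinear Schr\"odinger equation with a variable dispersion coefficient,
\begin{subequations}
\begin{align}
\label{eq}
iu_t+(\beta u_x)_x+i|u|^2u_x&=0,\qquad x\in\R,\\
\label{data}
u(x,0)&=u_0(x).
\end{align}
\end{subequations}
Throughout, $\beta=\beta(x)$ is smooth and positive and $\beta'\in C_0^\infty(\R)$. Each $u_0\in H^2(\R)$ gives a unique maximal solution $u\in C([0,T);H^2(\R))$. If $T<\infty$ then $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T$, and we say that $u$ \emph{blows up}. The flow conserves the mass and the energy
$$
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\Big(\beta|u_x|^2+\frac12|u|^2\imag(\overline u u_x)\Big)dx,
$$
while the momentum $P(u)=\imag\int\overline u u_x\,dx$ obeys
\begin{equation}
\label{Pdot}
\frac{dP}{dt}=-\int\beta'|u_x|^2\,dx .
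\end{equation}

When $\beta\equiv1$, the substitution $v=u\exp(-\frac i2\int_{-\infty}^x|u|^2)$ turns \eqref{eq} into the DNLS equation
\begin{equation}
\label{DNLS}
iv_t+v_{xx}+i(|v|^2v)_x=0 .
\end{equation}
This equation is $L^2$-critical, and it was long unknown whether its solutions can blow up. The conservation laws give global existence for $M<2\pi$ \cite{HO92} and for $M<4\pi$ \cite{Wu15}. Larger data were reached through the inverse scattering method of Kaup and Newell \cite{KN78}. Jenkins, Liu, Perry and Sulem proved global well-posedness on a spectrally determined open and dense subset of the weighted space $H^{2,2}(\R)$ \cite{JLPS18}, and then on the whole space \cite{JLPS20}; see also \cite{PSS17}. Bahouri and Perelman \cite{BP22} treated all data in $H^{1/2}(\R)$, and Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV22} all data in $L^2(\R)$. The periodic problem is globally well-posed as well \cite{BP26}. Blow-up does occur for \eqref{DNLS} in the presence of a Dirichlet boundary \cite{Tan04,Wu13}, and it is observed numerically for supercritical powers \cite{LSS13}.

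It is natural to ask whether the absence of blow-up for \eqref{DNLS} survives a small change of the equation. We will show that it does not, however small, smooth and localized the change in $\beta$ may be. The singularities are modelled on the function
\begin{equation}
\label{Q}
Q(x)=\frac{2}{\cosh x+i\sinh x},\qquad Q''-Q+i|Q|^2Q'=0 .
\end{equation}
Thus $e^{it}Q$ is the standing soliton of \eqref{eq} with $\beta\equiv1$. It has zero energy, $\|Q\|_{L^2}^2=\|Q'\|_{L^2}^2=2\pi$, and $P(Q)=-4$. For $\lam>0$ and $y,\theta\in\R$ we set
$$
S_{\lam,y,\theta}(x)=e^{i\theta}\Big(\frac{\beta(y)}{\lam}\Big)^{1/2}Q\Big(\frac{x-y}{\lam}\Big).
$$
Our first result describes all singularities below twice the mass of the soliton.

\begin{theorem}
\label{thm:profile}
Let $u$ be a solution of \eqref{eq} which blows up at time $T$, and suppose that
\begin{equation}
\label{4pi}
\limsup_{t\to T}\int\frac{|u(x,t)|^2}{\beta(x)}\,dx<4\pi ,
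\end{equation}
as is the case if $M(u_0)<4\pi\min\beta$. Then there are a point $x_*\in\supp\beta'$ with $\beta'(x_*)\geq0$ and functions $\lam(t)>0$, $y(t)$, $\theta(t)$ such that, as $t\to T$:
\begin{itemize}
\item[(i)] $y(t)\to x_*$ and
$$
\lam(t)\,\big\|\partial_x\big(u(t)-S_{\lam(t),y(t),\theta(t)}\big)\big\|_{L^2}\to0 ;
$$
\item[(ii)] $\lam(t)/(T-t)\to\dfrac\pi2\beta'(x_*)$.
\end{itemize}
In particular, if $\beta'(x_*)>0$, then
$$
\lim_{t\to T}\,(T-t)\,\|u_x(t)\|_{L^2}=\frac1{\beta'(x_*)}\Big(\frac{8\beta(x_*)}{\pi}\Big)^{1/2}.
$$
\end{theorem}

Our main result is that such singularities do form, and that they are stable.

\begin{theorem}
\label{thm:stable}
Suppose that $\beta'(x_0)>0$. There is an $\eps_0>0$ with the following property. Let $0<\lam_0<\eps\leq\eps_0$ and let $u_0\in H^2(\R)$ satisfy
\begin{equation}
\label{near}
\|u_0-S_{\lam_0,x_0,0}\|_{L^2}+\lam_0\|\partial_x(u_0-S_{\lam_0,x_0,0})\|_{L^2}<\eps .
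\end{equation}
Then the solution of \eqref{eq}--\eqref{data} blows up, and the conclusions of Theorem \ref{thm:profile} hold with $\beta'(x_*)>0$. Moreover, uniformly as $\eps\to0$,
$$
T=(1+o(1))\frac{2\lam_0}{\pi\beta'(x_0)},\qquad x_*=x_0+o(1).
$$
\end{theorem}

Condition \eqref{near} is open in the $H^1$ topology. The map $u(x,t)\mapsto\overline{u(-x,-t)}$ takes solutions for $\beta(x)$ to solutions for $\beta(-x)$, so points with $\beta'(x_0)<0$ produce blow-up in negative time.

\begin{corollary}
\label{cor:iff}
All $H^2$ solutions of \eqref{eq} exist for all $t\in\R$ if and only if $\beta$ is constant. If $\beta$ is not constant, all solutions with $M<2\pi\min\beta$ exist for all $t\in\R$, and the number $2\pi\min\beta$ cannot be increased.
\end{corollary}

If $\beta$ has the shape of a well, the data need not be close to a soliton.

\begin{theorem}
\label{thm:negative}
Suppose that $x\beta'(x)\geq0$ on $\R$, that $\beta''(0)>0$, and that $x\beta'(x)>0$ for $0<|x|\leq R$. If $u_0\in H^2(\R)$ satisfies
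$$
E(u_0)<0,\qquad M(u_0)<2\pi\min\{\beta(-R),\beta(R)\},
$$
then the solution blows up in both directions of time.
\end{theorem}

Data of negative energy exist for each mass above $2\pi\beta(0)$; one may take a multiple of $S_{\lam,0,0}$ with $\lam$ small. If the well is shallow, Theorem \ref{thm:profile} describes all the solutions in Theorem \ref{thm:negative}.

\begin{remark}
The mechanism can be described heuristically as follows. In a homogeneous medium, a soliton of mass $m$ moves to the right if $m>2\pi\beta$. When it enters a region where $\beta$ increases, it slows down as it approaches the point where $m=2\pi\beta(x)$. It cannot turn back, since solitons moving to the left have positive energy. Its momentum $-4\beta/\lam$ is negative and continues to decrease by \eqref{Pdot}, which gives $\dot\lam\approx-\frac\pi2\beta'$.

Blow-up in inhomogeneous media has been studied for the critical NLS equation by Merle \cite{Merle96} and by Rapha\"el and Szeftel \cite{RS11}. There the homogeneous equation already has singular solutions, and those of Bourgain and Wang, which have the rate $(T-t)^{-1}$, are unstable \cite{MRS13}. Here the inhomogeneity is the only source of blow-up and this rate is stable, as it is for the critical KdV equation \cite{MMR14}.
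\end{remark}

\begin{remark}
Three questions are left open. We do not classify singularities when \eqref{4pi} fails. We do not know whether the case $\beta'(x_*)=0$ occurs; there Theorem \ref{thm:profile} gives only $\lam=o(T-t)$. Finally, we do not prove that $u-S_{\lam,y,\theta}$ has a limit in $L^2$.
\end{remark}

The proofs of Theorems \ref{thm:profile} and \ref{thm:stable} rest on the Lax representation of the homogeneous equation. For a function $q$ we write
$$
\rho=|q|^2,\quad j=\imag(\overline q q_x),\quad e(q)=|q_x|^2+\tfrac12\rho j,\quad \calE(q)=\int e(q)\,dx .
$$
For $z\in\C^+$, $\zeta=\sqrt z$ in the first quadrant, and $\sigma_3=\operatorname{diag}(1,-1)$, let
\begin{align*}
U&=-i\Big(z-\frac\rho4\Big)\sigma_3+\zeta\begin{pmatrix}0&q\\-\overline q&0\end{pmatrix},\\
V&=-i\Big(2z^2-z\rho+\frac j2+\frac{\rho^2}8\Big)\sigma_3
+\zeta\begin{pmatrix}0&(2z-\frac\rho2)q+iq_x\\-(2z-\frac\rho2)\overline q+i\overline q_x&0\end{pmatrix}.
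\end{align*}
This is the Lax pair of \cite{KN78} in the gauge of \eqref{eq}. If $dU$ denotes the derivative of $U$ with respect to $q$, a direct computation gives
\begin{equation}
\label{ZC}
dU[\,iq_{xx}-\rho q_x\,]-V_x+[U,V]=0 .
\end{equation}
We study the spectral problem
\begin{equation}
\label{LS}
\psi_x=U\psi
\end{equation}
with the potential $q=u/\sqrt\beta$. Close to a singularity it has one distinguished eigenvalue $z$. Its modulus gives the width $\lam=1/(2|z|)$ of the bubble, and its norming constant gives the position $X$. We prove that
$$
\dot z=O(\lam^{-2}),\qquad \dot X=-4\beta(X)\real z+O(1).
$$
Conservation of energy shows that $-\real z$ is essentially nonnegative and that it controls the distance from $u$ to the soliton. The position is therefore a Lyapunov function. Since it converges, $u$ converges to the soliton. No dispersive estimate for the linearized equation is needed.

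Several of the tools are classical. Perturbation formulas for scattering data go back to \cite{KM77,KN78b}. The B\"acklund transformation that removes an eigenvalue was used for \eqref{DNLS} in \cite{PSS17,BP22,SWY26}. The proof of Theorem \ref{thm:negative} is a localized virial argument in the manner of \cite{OT91,Wu13}.

The paper is arranged as follows. Section \ref{sec:prelim} collects the local theory, a coercivity estimate and the trace formulas. Section \ref{sec:direct} treats \eqref{LS} at a fixed time, with estimates that are uniform for potentials of mass below $4\pi$. In Section \ref{sec:dynamics} we derive the equations for $z$ and $X$ and prove Theorems \ref{thm:profile} and \ref{thm:stable} and Corollary \ref{cor:iff}. Appendix \ref{app:local} contains the proof of the local theory, and Appendix \ref{app:negative} that of Theorem \ref{thm:negative}.

\subsection*{Notation Index}

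\begin{itemize}
\item[$M,E,P$] Mass, energy and momentum of $u$
\item[$\rho,j,e,\calE$] Densities and energy of $q$; a tilde refers to $\tq$
\item[$\xi,\eta,\vartheta$] Real part, imaginary part and argument of $z$
\item[$\lam,\kappa$] $\kappa=1/\lam=2|z|$
\item[$\psi^\pm,a,B$] Jost solutions, their Wronskian, norming constant
\item[$X$] Position of the bubble, \eqref{X}
\item[$\alpha,s,p,\tq$] B\"acklund variables, \eqref{def:B}
\item[$\calU_\delta$] Set of concentrated functions, Proposition \ref{prop:eigen}
\end{itemize}
Constants $c$, $C$ and those implied by $\lesssim$, $\asymp$, $O(\cdot)$ are positive and may depend on $\beta$ and on the parameter $\delta$ below.

\section{Preliminaries}
\label{sec:prelim}

The following proposition is proved in Appendix \ref{app:local}.

\begin{proposition}
\label{prop:local}
For $u_0\in H^2(\R)$ there is a unique maximal solution $u\in C([0,T);H^2)\cap C^1([0,T);L^2)$ of \eqref{eq}--\eqref{data}. It conserves $M$ and $E$. If $T<\infty$, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T$.
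\end{proposition}

If $\varphi$ is real and bounded with all its derivatives, integration by parts gives
\begin{multline}
\label{virial}
\frac d{dt}\int\varphi\imag(\overline uu_x)\,dx\\
=\int\Big((2\varphi'\beta-\varphi\beta')|u_x|^2+\varphi'|u|^2\imag(\overline uu_x)-\frac12(\beta\varphi'')'|u|^2\Big)dx .
\end{multline}
The case $\varphi=1$ is \eqref{Pdot}. If $u=\sqrt\beta\,q$, then
\begin{equation}
\label{Eq}
E(u)=\int\beta^2e(q)\,dx+O(\|q\|_{L^2}^2).
\end{equation}

The next lemma is a weighted form of the sharp Gagliardo--Nirenberg inequality.

\begin{lemma}
\label{lemma:coercive}
Let $\delta>0$, let $\chi$ be real and smooth with $\chi,\chi'$ bounded, and let $u\in H^1(\R)$ satisfy $\int_{\supp\chi}|u|^2/\beta\leq2\pi-\delta$. Then
$$
\int\chi^2\Big(\beta|u_x|^2+\frac12|u|^2\imag(\overline uu_x)\Big)\geq c\int\chi^2|u_x|^2-C\int\chi'^2|u|^2 ,
$$
with constants independent of $\chi$.
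\end{lemma}

\begin{proof}
Let $A=|u|$ and $\beta_1=(1-\epsilon)\beta$, with $\epsilon>0$ so small that $\int_{\supp\chi}A^2/\beta_1\leq2\pi-\delta/2$. Completing the square in $\imag(\overline uu_x)$, we find
$$
\beta|u_x|^2+\frac12|u|^2\imag(\overline uu_x)\geq c|u_x|^2+cA^6+\beta_1A_x^2-\frac{A^6}{16\beta_1}.
$$
There is a function $\Theta$ with $\Theta_x=\mathbf 1_{\supp\chi}A^2/(2\beta_1)$ and $|\Theta|\leq\pi/2-\delta/8$. On $\supp\chi$,
$$
\beta_1A_x^2-\frac{A^6}{16\beta_1}=\beta_1\Big(A_x+\frac{A^3}{4\beta_1}\tan\Theta\Big)^2-\frac18\big(A^4\tan\Theta\big)_x .
$$
Multiply by $\chi^2$ and integrate. The last term contributes at least $-C\int|\chi\chi'|A^4$, which is bounded below by $-c\int\chi^2A^6-C\int\chi'^2A^2$.
\end{proof}

We now recall the standard facts about \eqref{LS}. For $q\in H^1(\R)$ and $z\in\C^+$ there are unique solutions $\psi^\pm$, the Jost solutions, with
$$
\lim_{x\to-\infty}e^{izx}\psi^-=\binom10,\qquad\lim_{x\to+\infty}e^{-izx}\psi^+=\binom01 .
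$$
The functions $e^{\mp izx}\psi^\pm$ solve Volterra equations. As bounded functions on the half-lines $\pm x\geq x_0$, they depend analytically on $z$ and smoothly on $q\in L^2$. The zeros in $\C^+$ of
$$
a(z)=\det(\psi^-,\psi^+)
$$
are the \emph{eigenvalues} of $q$. At an eigenvalue, $\psi^-=B\psi^+$ with a \emph{norming constant} $B\neq0$, and $a'(z)$ is a nonzero multiple of $\int\det(\psi^-,U_z\psi^-)\,dx$.

We use the following trace formulas \cite{KN78}, \cite[Section 2]{BP22}, written in our normalization. Suppose that $q\in C_0^\infty(\R)$ and that $a$, which is then entire, has no real zeros. Let $z_1,\dots,z_N$ be the eigenvalues, repeated according to multiplicity. Then $\xi\log|a(\xi)|\leq0$ for real $\xi$, and
\begin{align}
\label{trace.M}
\|q\|_{L^2}^2&=4\sum_k\arg z_k-\frac2\pi\int_\R\log|a(\xi)|\,\frac{d\xi}{\xi},\\
\label{trace.E}
\calE(q)&=8\sum_k\imag z_k^2-\frac8\pi\int_\R\xi\log|a(\xi)|\,d\xi .
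\end{align}
Such potentials are dense in $H^1(\R)$ \cite[Section 3.2]{JLPS18}. By \eqref{trace.M} and Hurwitz's theorem, every $q\in H^1(\R)$ satisfies
\begin{equation}
\label{count}
4\sum_k\arg z_k\leq\|q\|_{L^2}^2 ,
\end{equation}
where the eigenvalues are counted with multiplicity.

\section{The Direct Spectral Problem}
\label{sec:direct}

In this section time is fixed. We write $z=\xi+i\eta=|z|e^{i\vartheta}$ and $\kappa=1/\lam=2|z|$. The problem \eqref{LS} is invariant under translations and under the scaling $q\mapsto\ell^{1/2}q(\ell\,\cdot)$, $z\mapsto\ell z$, so we may often assume that $\lam=1$.

\subsection{Removing an Eigenvalue}

Let $\psi$ be a nonzero solution of \eqref{LS}. Set $d=\zeta|\psi_1|^2+\overline\zeta|\psi_2|^2$, which has positive real part, and
\begin{equation}
\label{def:B}
\alpha=\arg d,\qquad s=\frac{4\eta\,\psi_1\overline{\psi_2}}{\overline d},\qquad p=q+s,\qquad\tq=e^{-2i\alpha}p .
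\end{equation}
The function $\tq$ is the B\"acklund transform of $q$. The angle $\alpha$ measures the relative size of the components of $\psi$:
\begin{equation}
\label{tan}
\tan\alpha=\frac{|\psi_1|^2-|\psi_2|^2}{|\psi_1|^2+|\psi_2|^2}\,\tan\frac\vartheta2,\qquad|\alpha|\leq\frac\vartheta2 .
\end{equation}
Because $\beta$ is not constant, we need local versions of the usual identities for the mass and energy of $\tq$.

\begin{proposition}
\label{prop:B}
Let $q\in H^1(\R)$ and write $\overline qp=\nu+i\mu$. Then
\begin{gather}
\label{B1}
4\alpha_x=\trho-\rho,\qquad|s|^2=4\kappa\cos2\alpha-8\xi,\\
\label{B2}
s_x=\frac i2\trho\,s+i\kappa\big(e^{2i\alpha}q-e^{-2i\alpha}p\big),
\end{gather}
and $e(q)-e(\tq)=F_x$, where
\begin{equation}
\label{F}
F=\frac12\mu\nu+2\kappa\nu\sin2\alpha-4\xi(\mu+2\kappa\sin2\alpha)+\kappa^2\sin4\alpha .
\end{equation}
If $\psi$ is an eigenfunction, then $\tq\in H^1(\R)$ and
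\begin{equation}
\label{B.global}
\|\tq\|_{L^2}^2=\|q\|_{L^2}^2-4\vartheta,\qquad\calE(\tq)=\calE(q)-16\xi\eta .
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau=(\overline\zeta|\psi_1|^2-\zeta|\psi_2|^2)/\overline d$. The definitions give the formula for $|s|^2$ and the relation $2\eta\tau=-i(\kappa e^{2i\alpha}-2\xi)$. From \eqref{LS},
$$
\frac{d_x}{d}=2\eta\overline\tau+\frac i2q\overline s,\qquad
(\psi_1\overline{\psi_2})_x=-2i\Big(\xi-\frac\rho4\Big)\psi_1\overline{\psi_2}-\tau\overline d\,q .
$$
The imaginary part of the first equation is $\alpha_x=\frac14|s|^2+\frac12\real(q\overline s)$, which proves \eqref{B1}. The two equations together give
$$
s_x=-4i\xi p+i\kappa e^{2i\alpha}(p+q)+\frac i2\overline q\,s\,p ,
$$
and this becomes \eqref{B2} when $\xi$ is eliminated by \eqref{B1}. We may rewrite \eqref{B2} as
\begin{equation}
\label{B3}
q_x+i\Big(\kappa e^{2i\alpha}-\frac{\trho}2\Big)q=e^{2i\alpha}\Big[\tq_x+i\Big(\kappa e^{-2i\alpha}-\frac\rho2\Big)\tq\Big].
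\end{equation}

Next, $\imag(\overline pp_x)=\tj+\frac12\trho(\trho-\rho)$. By \eqref{B2},
$$
\imag(\overline pp_x)-j+\mu_x=\imag\big((\overline p+\overline q)s_x\big)=\Big(\frac{\trho}2-\kappa\cos2\alpha\Big)(\trho-\rho).
$$
Hence $j-\tj=G_x$ with $G=\mu+2\kappa\sin2\alpha$. Differentiating $\overline qp$, we also find
$$
\trho j-\rho\tj=\mu\nu_x-\nu\mu_x+\frac12\rho\trho(\trho-\rho).
$$
The squared modulus of \eqref{B3} is the identity
\begin{multline*}
|q_x|^2-|\tq_x|^2=-2\kappa\cos2\alpha\;G_x+\kappa\sin2\alpha\;(\rho+\trho)_x+4\kappa^2\alpha_x\\
+\trho j-\rho\tj-\frac14\rho\trho(\trho-\rho).
\end{multline*}
Add to it one half of $\rho j-\trho\tj=(\rho+\trho)G_x-(\trho j-\rho\tj)$, and substitute $\rho+\trho=2\nu+4\kappa\cos2\alpha-8\xi$. The result is
$$
e(q)-e(\tq)=(\nu-4\xi)G_x+\frac12(\mu\nu_x-\nu\mu_x)+2\kappa\nu_x\sin2\alpha+4\kappa^2\alpha_x\cos4\alpha=F_x .
$$

For an eigenfunction, $\alpha(\pm\infty)=\mp\vartheta/2$, so $\tq\in L^2$ by \eqref{B1}. Since $s$ is bounded, \eqref{B3} gives $\tq\in H^1$. Finally $F(\pm\infty)=\pm8\xi\eta$, and \eqref{B.global} follows.
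\end{proof}

\begin{lemma}
\label{lemma:exists}
If $q\in H^1(\R)$, $0<\|q\|_{L^2}^2<4\pi$ and $\calE(q)\leq0$, then $q$ has an eigenvalue with $\vartheta\geq\pi/2$.
\end{lemma}

\begin{proof}
We have $\calE((1+\epsilon)q)<0$ for $\epsilon>0$. Hence $q$ is the $H^1$ limit of potentials $q_n$ to which \eqref{trace.E} applies and which have $\calE(q_n)<0$. Each $q_n$ has an eigenvalue $z_n$ with $\vartheta_n>\pi/2$, and $\vartheta_n$ stays away from $\pi$ by \eqref{count}. It suffices to show that $|z_n|$ is bounded above and below, for then a limit point of $z_n$ is a zero of $a$.

At some point $\alpha=0$ and $\alpha_x\leq0$. There $8|z_n|\leq|s|^2\leq4|q_n|^2$ by \eqref{B1}, which is the upper bound. By \eqref{B.global}, the mass of $\tq_n$ stays below $2\pi$ and $\calE(\tq_n)\leq8|z_n|^2$. Lemma \ref{lemma:coercive} with $\beta=\chi=1$ gives $\|\partial_x\tq_n\|_{L^2}\leq C|z_n|$, so $\|\tq_n\|_{L^\infty}^2\leq C|z_n|$. As $|s|^2\leq16|z_n|$, we obtain $\|q_n\|_{L^\infty}^2\leq C|z_n|$, which is the lower bound.
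\end{proof}

\subsection{Localization of the Eigenfunction}

Fix $0<\delta<1/10$. The estimates of this subsection come from the inequality
\begin{equation}
\label{cone}
\alpha_x\geq-\rho/4 ,
\end{equation}
which holds for every solution of \eqref{LS} by \eqref{B1}.

\begin{lemma}
\label{lemma:half}
Let $\lam=1$, $\pi/4\leq\vartheta\leq\pi-\delta$ and $\int_{x_0}^\infty\rho\leq4\vartheta-2\delta$. Then, on $[x_0,\infty)$:
\begin{itemize}
\item[(i)] the ratio $f=\psi_1^+/\psi_2^+$ satisfies $\|f\|_{L^2\cap L^\infty}\leq C$;
\item[(ii)] $|\psi^+(x)|\asymp|\psi^+(x_0)|e^{-\eta(x-x_0)}$;
\item[(iii)] there is a solution $\phi$ with $\det(\psi^+,\phi)=1$ and $|\psi^+||\phi|\leq C$ whose ratio $g=\phi_2/\phi_1$ satisfies $\|g\|_{L^2\cap L^\infty}\leq C$.
\end{itemize}
Any solution for which $\psi_1/\psi_2$ is bounded near $+\infty$ is a multiple of $\psi^+$. The same statements hold on $(-\infty,x_0]$ for $\psi^-$, with the two components interchanged.
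\end{lemma}

\begin{proof}
Let $\phi$ be a solution with $\phi_2(x_0)=0$, and let $\alpha_+$ and $\alpha_\phi$ be the angles of $\psi^+$ and $\phi$. By \eqref{cone},
$$
\alpha_+(x)\leq-\frac\vartheta2+\frac14\int_x^\infty\rho,\qquad\alpha_\phi(x)\geq\frac\vartheta2-\frac14\int_{x_0}^x\rho ,
$$
so that $\alpha_\phi-\alpha_+\geq\delta/2$. By \eqref{tan}, $f$ and $g$ are bounded and $|\det(\psi^+,\phi)|\geq c|\psi^+||\phi|$. The ratios solve the Riccati equations
$$
f_x=-2i\Big(z-\frac\rho4\Big)f+\zeta(q+\overline qf^2),\qquad g_x=2i\Big(z-\frac\rho4\Big)g-\zeta(\overline q+qg^2).
$$
Being bounded, they satisfy
$$
|f(x)|\leq C\int_x^\infty e^{-2\eta(y-x)}|q(y)|\,dy,\qquad|g(x)|\leq C\int_{x_0}^xe^{-2\eta(x-y)}|q(y)|\,dy .
$$
This proves (i) and, after $\phi$ is normalized, (iii). Statement (ii) follows from $(\log|\psi_2^+|)_x=-\eta-\real(\zeta\overline qf)$ and $\int|qf|\leq C$. The same argument shows that any solution with a bounded ratio $\psi_1/\psi_2$ decays, so its Wronskian with $\psi^+$ vanishes. The left half-line is treated in the same way.
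\end{proof}

\begin{definition}
A pair $(q,z)$ is \emph{$\delta$-admissible} if $q\in H^1(\R)$, $z$ is an eigenvalue of $q$, $\|q\|_{L^2}^2\leq4\pi-12\delta$ and $\vartheta\geq\pi/2-\delta$. Its \emph{position} is
\begin{equation}
\label{X}
X=\frac{\log|B|}{2\eta}.
\end{equation}
\end{definition}

By \eqref{count}, such an eigenvalue is simple, it is the only one with $\vartheta\geq\pi/2-\delta$, and $\vartheta\leq\pi-3\delta$. In particular $\eta\asymp1/\lam$.

\begin{proposition}
\label{prop:loc}
Let $(q,z)$ be $\delta$-admissible and let $\psi$ be an eigenfunction. Then:
\begin{itemize}
\item[(i)] $|\psi(x)|\asymp|\psi(X)|e^{-\eta|x-X|}$.
\item[(ii)] $\|\alpha+\frac\vartheta2\sgn(\cdot-X)\|_{L^1}\leq C\lam$. The interval $|x-X|\leq C\lam$ contains a zero of $\alpha$, and the integral of $\rho$ over it is at least $\pi$.
\item[(iii)] There is a solution $\phi$ with $\det(\psi,\phi)=1$, $|\psi||\phi|\leq C$ and
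$$
\|\psi_1\phi_1\|_{L^2}^2+\|\psi_2\phi_2\|_{L^2}^2+\|\psi_1\phi_2+\psi_2\phi_1+\sgn(\cdot-X)\|_{L^1}\leq C\lam .
$$
\item[(iv)] If $\|q_x\|_{L^2}\leq C_0/\lam$, then $\big|\int\det(\psi,U_z\psi)\,dx\big|\geq c\lam|\psi(X)|^2$, where $c$ depends also on $C_0$.
\end{itemize}
\end{proposition}

\begin{proof}
We may take $\lam=1$. Let $X_+$ be the first point at which $\alpha=-(\vartheta-\delta)/2$, and let $X_-$ be the last point before $X_+$ at which $\alpha=(\vartheta-\delta)/2$. On $[X_-,X_+]$ we have $|s|^2=4(\cos2\alpha-\cos\vartheta)\geq c$. Since $\|s\|_{L^2}\leq\|q\|_{L^2}+\|\tq\|_{L^2}\leq C$, it follows that $X_+-X_-\leq C$. By \eqref{cone}, this interval carries mass at least $4(\vartheta-\delta)\geq\pi$.

Again by \eqref{cone}, each of the half-lines $(-\infty,X_+]$ and $[X_-,\infty)$ carries mass at least $4\vartheta-2\delta$. Each of $[X_+,\infty)$ and $(-\infty,X_-]$ therefore carries at most
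$$
4\pi-12\delta-(4\vartheta-2\delta)\leq4\vartheta-2\delta ,
$$
and Lemma \ref{lemma:half} applies to both. On $[X_-,X_+]$ the fundamental matrix of \eqref{LS} and its inverse are bounded, by Gronwall's inequality. Thus
$$
e^{\eta X_-}\asymp|\psi^-(X_-)|\asymp|\psi^-(X_+)|\asymp|B|e^{-\eta X_+},
$$
which shows that $|X-X_\pm|\leq C$ and proves (i). By \eqref{tan}, $|\alpha+\vartheta/2|\leq C|f|^2$ on the right half-line, and similarly on the left. This proves (ii).

For (iii), take the solution $\phi$ that Lemma \ref{lemma:half} provides on the right, where
$$
\psi_1\phi_1=f\,\psi_2\phi_1,\qquad\psi_2\phi_2=g\,\psi_2\phi_1,\qquad\psi_1\phi_2+\psi_2\phi_1=-1+2fg\,\psi_2\phi_1 .
$$
If $|\psi(X)|=1$, then $\phi$ differs from the solution provided on the left by a bounded multiple of $\psi$. The estimates on the left follow in the same way, with the help of (i).

If (iv) fails, there are pairs $(q_n,z_n)$ with $\lam=1$ and $X=0$, with $q_n$ bounded in $H^1$ and $|\psi_n(0)|=1$, for which the integral tends to zero. Along a subsequence, $z_n\to z$, $q_n\rightharpoonup q$ and $\psi_n\to\psi$ locally uniformly. By (i), $\psi$ is an eigenfunction of $q$ and $\int\det(\psi,U_z\psi)=0$. So $z$ is a multiple eigenvalue, and $\|q\|_{L^2}^2\geq8\vartheta\geq4\pi-8\delta$ by \eqref{count}. This is a contradiction.
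\end{proof}

\subsection{The Eigenvalue of a Concentrated Solution}

We now return to the variable coefficient and put $q=u/\sqrt\beta$.

\begin{proposition}
\label{prop:eigen}
There is an $\eps_\delta>0$ with the following property. Let $\calU_\delta$ be the set of $u\in H^1(\R)$ such that
$$
\int\frac{|u|^2}\beta\,dx\leq4\pi-12\delta,\qquad\|u_x\|_{L^2}\geq\frac1{\eps_\delta},\qquad E(u)\leq\eps_\delta\|u_x\|_{L^2}^2 .
$$
For each $u\in\calU_\delta$ there is a unique $z$ such that $(q,z)$ is $\delta$-admissible. It satisfies $1/\lam\asymp\|u_x\|_{L^2}\asymp\|q_x\|_{L^2}$, and
\begin{gather}
\label{mass}
M(u)=4\vartheta\beta(X)+\int\beta\trho\,dx+O(\lam),\\
\label{energy}
c\lam^2\|\tq_x\|_{L^2}^2+2\beta(X)^2\sin2\vartheta\leq\lam^2E(u)+C\lam .
\end{gather}
In particular, with $E_+=\max(E(u),0)$,
\begin{equation}
\label{cos}
\cos\vartheta\leq C(\lam+\lam^2E_+).
\end{equation}
\end{proposition}

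\begin{proof}
Let $u_n$ satisfy the three conditions with $\eps_\delta$ replaced by numbers tending to zero. For the first assertions it is enough to show that, along a subsequence, $q_n$ has an eigenvalue $z_n$ with $\vartheta_n\geq\pi/2-\delta$ such that $z_n/\|\partial_xq_n\|_{L^2}$ converges in $\C^+$.

Rescale so that $\|\partial_xq_n\|_{L^2}=1$. The weight $\beta^2$ becomes a function $b_n$ with $b_n\asymp1$ and $\|b_n'\|_{L^\infty}\to0$, and $\limsup\int b_ne(q_n)\leq0$ by \eqref{Eq}. We apply the profile decomposition for bounded sequences in $H^1$ \cite{HK05}. Along a subsequence,
$$
q_n=\sum_{k\leq K}q^k(\cdot-y_n^k)+r_n^K ,
$$
where the translations $y_n^k$ diverge from one another, $r_n^K(\cdot+y_n^k)\rightharpoonup0$ for $k\leq K$, and $\limsup_n\|r_n^K\|_{L^6}\to0$ as $K\to\infty$. We may assume that $b_n(y_n^k)\to b^k>0$. Then
$$
\int b_ne(q_n)=\sum_{k\leq K}b^k\calE(q^k)+\int b_n|\partial_xr_n^K|^2+o(1)
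$$
as $n\to\infty$ and then $K\to\infty$. If every nonzero profile had positive energy, all profiles would vanish and $\partial_xq_n$ would tend to zero in $L^2$. So, after a translation, $q_n\rightharpoonup q_\infty\neq0$ with $\calE(q_\infty)\leq0$.

By Lemma \ref{lemma:exists}, $q_\infty$ has an eigenvalue $z_\infty$ with $\arg z_\infty\geq\pi/2$, and by \eqref{count} its mass is at least $2\pi$. Choose $R$ so that, for large $n$, the mass of $q_n$ outside $[-R,R]$ is at most $2\pi-10\delta$. For $z$ in a small disc around $z_\infty$, Lemma \ref{lemma:half} shows that the ratio $f_n=\psi_1^+/\psi_2^+$ of $q_n$ is bounded on $[R,\infty)$, uniformly in $n$ and $z$. Any limit of $f_n$ is a bounded solution of the Riccati equation for $q_\infty$, so it is the corresponding ratio for $q_\infty$. The same holds for $g_n=\psi_2^-/\psi_1^-$ on $(-\infty,-R]$.

Consider the Wronskian of the two solutions with values $(1,g_n(-R))$ at $-R$ and $(f_n(R),1)$ at $R$. It is analytic in $z$, its zeros are the eigenvalues of $q_n$, and it converges locally uniformly to the same function for $q_\infty$. The limit vanishes at $z_\infty$, but not identically, by \eqref{count}. Hurwitz's theorem gives eigenvalues $z_n\to z_\infty$, as required.

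Now let $u\in\calU_\delta$. Multiply $\rho=\trho-4\alpha_x$ by $\beta$ and integrate by parts. Proposition \ref{prop:loc}(ii) gives \eqref{mass}. Next, $|q|+|p|\lesssim\lam^{-1/2}$ and $\|\overline qp\|_{L^1}\lesssim1$. So \eqref{F} and Proposition \ref{prop:loc}(ii) give
$$
\|F-8\xi\eta\sgn(\cdot-X)\|_{L^1}\lesssim1/\lam .
$$
Integrating $\beta^2F_x$ by parts and using \eqref{Eq} twice, we obtain
$$
E(u)=E(\sqrt\beta\,\tq)+16\beta(X)^2\xi\eta+O(1/\lam).
$$
Since $\|\tq\|_{L^2}^2\leq2\pi-8\delta$, Lemma \ref{lemma:coercive} yields $E(\sqrt\beta\,\tq)\geq c\|\tq_x\|_{L^2}^2-C$. This proves \eqref{energy}, and \eqref{cos} follows because $\sin\vartheta\geq c$.
\end{proof}

The argument of the eigenvalue alone decides whether $u$ is close to the standing soliton.

\begin{proposition}
\label{prop:rigid}
Consider a sequence $u\in\calU_\delta$ along which $\lam\to0$, $\lam^2E_+\to0$ and $\vartheta\to\pi/2$. There are $y=X+O(\lam)$ and $\theta\in\R$ such that
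\begin{equation}
\label{conv}
\lam\|\partial_x(u-S_{\lam,y,\theta})\|_{L^2}\to0 .
\end{equation}
Consequently
\begin{equation}
\label{PK}
\begin{gathered}
\lam P(u)=-4\beta(X)+o(1),\qquad\lam^2\|u_x\|_{L^2}^2=2\pi\beta(X)+o(1),\\
\lam^2\int\beta'|u_x|^2\,dx=2\pi\beta(X)\beta'(X)+o(1).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Let $y$ be the zero of $\alpha$ given by Proposition \ref{prop:loc}(ii). Translate $y$ to the origin, rescale so that $\kappa=1$, and multiply $q$ by a constant phase so that $s(0)<0$. Then $\xi\to0$. By \eqref{energy}, $\|\tq_x\|_{L^2}\to0$, and hence $p\to0$ uniformly.

Since $q=p-s$, equations \eqref{B1} and \eqref{B2} form a system for $(\alpha,s)$ forced by $p$. Its solution converges locally uniformly to the solution of
$$
\alpha_x=-\tfrac14|s|^2,\qquad s_x=-ie^{2i\alpha}s,\qquad\alpha(0)=0,\quad s(0)=-2 ,
$$
which is $\alpha=-\arctan\tanh x$, $s=-Q$. Moreover $\alpha_x<0$ wherever $|s|>2|p|$, and $|s|^2=4(\cos2\alpha-\cos\vartheta)$. Therefore, once $\alpha$ is close to $-\vartheta/2$, it stays close to $-\vartheta/2$ for all larger $x$, and $s$ stays small. The same argument applies on the left. Thus $q\to Q$ uniformly on $\R$.

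As $q$ is bounded in $H^1$, it converges to $Q$ weakly in $H^1$ and strongly in $L^6$. Let $b$ be the rescaled weight $\beta^2$. Then \eqref{Eq} and $\calE(Q)=0$ give
$$
\lam^2E(u)=\int b\,|\partial_x(q-Q)|^2\,dx+o(1).
$$
So $q_x\to Q'$ in $L^2$, and \eqref{conv} follows. Finally, \eqref{PK} follows from \eqref{conv}, the bound on the mass, and the values of $P(Q)$ and $\|Q'\|_{L^2}$.
\end{proof}

\section{The Formation of Singularities}
\label{sec:dynamics}

\subsection{Evolution of the Spectral Data}

For constant $\beta$ the eigenvalue is conserved and the position moves with velocity $-4\beta\xi$. The next proposition bounds the corrections when $\beta$ varies. The error in the velocity is smaller by a factor $\lam$ than the natural size $1/\lam$ of the main term, and this gain is essential.

\begin{proposition}
\label{prop:evol}
Let $u$ be an $H^2$ solution of \eqref{eq} with $u(t)\in\calU_\delta$ on a time interval. Then $z(t)$ and $X(t)$ are $C^1$ there, and
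\begin{align}
\label{zdot}
|\dot z|&\leq C\lam^{-2}\exp\big(-c\dist(X,\supp\beta')/\lam\big),\\
\label{Xdot}
\dot X&=-\frac{2\beta(X)}\lam\cos\vartheta+O(1).
\end{align}
\end{proposition}

\begin{proof}
The eigenvalue is simple and $q$ is $C^1$ in time with values in $L^2$. Hence $z$, $B$ and $X$ are $C^1$. The equation for $q$ is
$$
q_t=\beta(iq_{xx}-\rho q_x)+r,\qquad r=2i\beta'q_x-\frac12\beta'\rho q+\frac{i(\sqrt\beta\,\beta')'}{2\sqrt\beta}\,q .
$$
By \eqref{ZC}, with $z$ held fixed,
$$
U_t-(\beta V)_x+[U,\beta V]=\calR:=dU[r]-\beta'V .
$$
The matrix $\calR$ has trace zero and is supported in $\supp\beta'$. The bounds $\|q\|_{L^2}\lesssim1$ and $|z|+\|q_x\|_{L^2}\lesssim1/\lam$ give
\begin{equation}
\label{R}
\|\calR_{11}-2iz^2\beta'\|_{L^1}\lesssim\lam^{-1},\qquad\|\calR_{12}\|_{L^2}+\|\calR_{21}\|_{L^2}\lesssim\lam^{-3/2}.
\end{equation}
Let $\psi=\psi^-=B\psi^+$, evaluated at $z(t)$, and let $\omega=\psi_t-\beta V\psi$. Then
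$$
\omega_x=U\omega+N\psi,\qquad N=\calR+\dot zU_z .
$$
Integrating $\det(\psi,\omega)_x=\det(\psi,N\psi)$ over $\R$, we obtain
$$
\dot z\int\det(\psi,U_z\psi)\,dx=-\int\det(\psi,\calR\psi)\,dx .
$$
Now \eqref{zdot} follows from \eqref{R} and Proposition \ref{prop:loc}(i) and (iv).

For the position, let $\phi$ be as in Proposition \ref{prop:loc}(iii). Then
$$
\det(\omega,\phi)_x=N_{11}(\psi_1\phi_2+\psi_2\phi_1)+N_{12}\psi_2\phi_2-N_{21}\psi_1\phi_1 .
$$
By \eqref{zdot}, the matrix $N$ satisfies \eqref{R} with $2iz^2\beta'-i\dot z$ in place of $2iz^2\beta'$. For $L>|X|$, Proposition \ref{prop:loc}(iii) therefore gives
\begin{align*}
\det(\omega,\phi)\Big|_{-L}^{L}&=-\int_{-L}^L\sgn(x-X)\,(2iz^2\beta'-i\dot z)\,dx+O(1/\lam)\\
&=-2iz^2\big(\beta(L)+\beta(-L)-2\beta(X)\big)-2i\dot zX+O(1/\lam),
\end{align*}
uniformly in $L$. On the other hand, $V\to-2iz^2\sigma_3$ as $|x|\to\infty$. The asymptotics of the Jost solutions and the bound $|\psi||\phi|\leq C$ show that, as $L\to\infty$,
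\begin{align*}
\det(\omega,\phi)(L)&=\dot B/B+i\dot zL-2iz^2\beta(L)+o(1),\\
\det(\omega,\phi)(-L)&=i\dot zL+2iz^2\beta(-L)+o(1).
\end{align*}
Comparing the two computations, we find
$$
\dot B/B=4iz^2\beta(X)-2i\dot zX+O(1/\lam).
$$
Take real parts and use $\log|B|=2\eta X$. The terms in $\dot\eta X$ cancel, leaving $2\eta\dot X=-8\beta(X)\xi\eta+O(1/\lam)$. This is \eqref{Xdot}.
\end{proof}

\subsection{Description of the Singularity}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
The energy is constant and $\|u_x(t)\|_{L^2}\to\infty$. By \eqref{4pi} there is a $\delta$ such that $u(t)\in\calU_\delta$ for all $t$ close to $T$, and $\lam(t)\to0$. We allow constants to depend on $E$. From \eqref{zdot},
\begin{equation}
\label{lip}
|\dot\lam|\leq C,\qquad|\dot\vartheta|\leq C/\lam ,
\end{equation}
and in particular $\lam\leq C(T-t)$.

By \eqref{cos} we have $\cos\vartheta\leq C\lam$, so $\dot X\geq-C$ by \eqref{Xdot}. Hence $X(t)$ has a limit $x_*\in(-\infty,+\infty]$. If $x_*\notin\supp\beta'$, then \eqref{zdot} shows that $\dot z$ is bounded, which is incompatible with $\lam\to0$. So $x_*\in\supp\beta'$, and in particular $x_*$ is finite.

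Integrating \eqref{Xdot} and using $\cos\vartheta\leq C\lam$ again, we obtain
$$
\int^T|\cos\vartheta|\,\frac{dt}\lam<\infty .
$$
Introduce a new time $t'$ by $dt'=dt/\lam$. It tends to infinity as $t\to T$, because $\lam\leq C(T-t)$. As a function of $t'$, $\cos\vartheta$ is integrable, and it is Lipschitz by \eqref{lip}. Therefore $\vartheta\to\pi/2$, and Proposition \ref{prop:rigid} gives (i).

To prove (ii), set $\ell=-4\beta(x_*)/P$. By \eqref{PK}, $\ell/\lam\to1$. By \eqref{Pdot} and \eqref{PK},
\begin{equation}
\label{ell}
\dot\ell=-\frac{\ell^2}{4\beta(x_*)}\int\beta'|u_x|^2\,dx=-\frac\pi2\beta'(x_*)+o(1).
\end{equation}
Since $\ell$ is positive and tends to zero, we conclude that $\beta'(x_*)\geq0$ and that (ii) holds. The last assertion of the theorem follows from \eqref{PK}.
\end{proof}

\begin{remark}
The proof shows that $P\to-\infty$ at a singularity. By \eqref{Pdot}, if $\beta$ is nonincreasing, then all solutions with $M<4\pi\min\beta$ exist for all $t\geq0$.
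\end{remark}

\subsection{Stable Blow-Up}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
It suffices to consider a sequence of data satisfying \eqref{near} with $\eps\to0$, and to prove the conclusions for all late terms of the sequence. Below, $o(1)$ refers to this limit and is uniform in time. Write $\beta_0=\beta(x_0)$. From \eqref{near},
\begin{gather*}
M=2\pi\beta_0+o(1),\qquad\lam_0^2E=o(1),\qquad\int|u_0|^2/\beta=2\pi+o(1),\\
\lam_0P(u_0)=-4\beta_0+o(1),\qquad\lam_0^2\|\partial_xu_0\|_{L^2}^2=2\pi\beta_0+o(1).
\end{gather*}
Let $I=[0,t_1)$ be the largest interval with $t_1\leq\min\{T,\lam_0/\beta'(x_0)\}$ on which
\begin{equation}
\label{boot}
\int\frac{|u|^2}\beta\,dx\leq3\pi,\qquad\|u_x\|_{L^2}\geq\frac12\|\partial_xu_0\|_{L^2}.
\end{equation}
On $I$ we have $u\in\calU_\delta$ with $\delta=1/12$, and $\lam\leq C\lam_0$. By \eqref{near} and the last statement of Proposition \ref{prop:loc}(ii), $X(0)=x_0+o(1)$.

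We first show that the bubble stays near $x_0$. By \eqref{cos} and \eqref{Xdot},
$$
\vartheta\geq\frac\pi2-o(1),\qquad\dot X\geq-C-C\lam_0E_+=-\frac{o(1)}{\lam_0}.
$$
The length of $I$ is $O(\lam_0)$, so $X\geq x_0-o(1)$. On the other hand, \eqref{mass} gives $\beta(X)\leq\beta_0+o(1)$. Since $X$ is continuous and $\beta'(x_0)>0$, it follows that $X=x_0+o(1)$ on $I$. Returning to \eqref{mass}, we find
$$
\vartheta=\frac\pi2+o(1),\qquad\int\trho\,dx=o(1),\qquad\int\frac{|u|^2}\beta\,dx=4\vartheta+\int\trho\,dx=2\pi+o(1).
$$

Proposition \ref{prop:rigid} now applies, uniformly on $I$. As in \eqref{ell}, the function $\ell=-4\beta_0/P$ satisfies
$$
\ell=(1+o(1))\lam,\qquad\ell(0)=(1+o(1))\lam_0,\qquad\dot\ell=-\frac\pi2\beta'(x_0)+o(1).
$$
In particular $\ell$ decreases, and \eqref{PK} gives $\|u_x\|_{L^2}\geq(1-o(1))\|\partial_xu_0\|_{L^2}$. Both inequalities in \eqref{boot} have been improved, so $t_1=\min\{T,\lam_0/\beta'(x_0)\}$.

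Since $\ell$ is positive on $I$ and $\pi/2>1$, we must have $t_1=T<\lam_0/\beta'(x_0)$. The solution blows up, and $\ell\to0$ as $t\to T$. Integrating $\dot\ell$ gives the formula for $T$. Finally, \eqref{boot} implies \eqref{4pi}, so Theorem \ref{thm:profile} applies, with $x_*=x_0+o(1)$ and hence $\beta'(x_*)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
If $\beta$ is constant, a scaling and a gauge transformation reduce \eqref{eq} to \eqref{DNLS}, whose $H^2$ solutions are global by \cite{BP22}. If $\beta$ is not constant, there are points $x_0$ with $\beta'(x_0)\neq0$ at which $\beta(x_0)$ is arbitrarily close to $\min\beta$. Theorem \ref{thm:stable}, reflected if $\beta'(x_0)<0$, gives solutions that blow up and have mass arbitrarily close to $2\pi\beta(x_0)$. If $M<2\pi\min\beta$, then Lemma \ref{lemma:coercive} with $\chi=1$ bounds $\|u_x\|_{L^2}$ in terms of the energy, and the solution is global by Proposition \ref{prop:local}.
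\end{proof}

\appendix

\section{Local Theory}
\label{app:local}

We prove Proposition \ref{prop:local}. For $\beta\equiv1$ see \cite{HO92,HO16}, whose gauge transformation we use.

Write \eqref{eq} as $u_t+A(u)u=0$ with $A(u)=-i\partial_x\beta\partial_x+|u|^2\partial_x$, and let $H=1-\partial_x\beta\partial_x$. For $u,v$ in a bounded subset of $H^2$, the operator $A(u)$ is skew-adjoint on $L^2$ up to a bounded operator, the commutator $[H,A(u)]$ is bounded from $H^2$ to $L^2$, and $\|A(u)-A(v)\|_{H^2\to L^2}\lesssim\|u-v\|_{L^2}$. These are the hypotheses of Kato's theorem on quasi-linear evolution equations \cite{Kato75}. It gives a unique solution in $C_tH^2\cap C^1_tL^2$, on a time interval that depends only on $\|u_0\|_{H^2}$. The conservation laws follow by differentiation.

The $L^2$ estimate for the difference of two solutions, applied to $u(t+h)-u(t)$, gives
$$
\|u_t(t)\|_{L^2}\leq\|u_t(0)\|_{L^2}\exp\Big(C\int_0^t\|u\|_{L^\infty}\|u_x\|_{L^\infty}\,dt'\Big).
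$$
By the equation, the $H^2$ norm is therefore bounded as long as $u$ is bounded in $L^\infty_tH^1\cap L^1_tW^{1,\infty}$.

Let $y=\int_0^x\beta^{-1/2}$ and $u=\beta^{-1/4}w(y,t)$. Then
$$
iw_t+w_{yy}+i\beta^{-1}|w|^2w_y=V_0w+V_1|w|^2w,\qquad V_0,V_1\in C_0^\infty(\R).
$$
Put $\Lambda=\frac12\int_{-\infty}^x|u|^2/\beta$ and $W=e^{i\Lambda}w_y$. The local conservation of mass shows that $|\Lambda_t|\leq K(1+|w_y|)$, where $K$ denotes an increasing function of $\|u\|_{H^1}$. Since $2\Lambda_y=\beta^{-1}|w|^2$, the terms in $w_{yy}$ cancel from the equation for $W$, and
$$
|iW_t+W_{yy}|\leq K\big(|w_y|^2+|w_y|+|w|\big).
$$
The right side is bounded in $L^1+L^2$ by a function of $\|u\|_{H^1}$. On an interval $[t_0,t_0+h]$ with $h\leq1$, the Strichartz estimates give
$$
\|W\|_{L^\infty_tL^2\cap L^4_tL^\infty}\leq C\|W(t_0)\|_{L^2}+h^{3/4}K\big(\|u\|_{L^\infty_tH^1}\big).
$$
By a continuity argument, $u$ is bounded in $L^\infty_tH^1\cap L^4_tW^{1,\infty}$, and hence in $H^2$, for a time $h$ that depends only on $\|u(t_0)\|_{H^1}$. Thus $T<\infty$ forces $\|u_x(t)\|_{L^2}\to\infty$.

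\section{Solutions of Negative Energy}
\label{app:negative}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Choose $0<R'<R$ with $M<2\pi\min\{\beta(-R'),\beta(R')\}$. For small $\epsilon>0$, choose a smooth even function $\chi$ with $0\leq\chi\leq1$ such that
\begin{gather*}
\chi=0\ \text{ for }|x|\leq R',\qquad\chi\geq\epsilon\ \text{ for }|x|\geq R,\qquad\chi=1\ \text{ for large }|x|,\\
|\chi'|+|\chi''|\leq C\epsilon .
\end{gather*}
Let $\varphi(x)=\int_0^x(1-\chi^2)$. This function is bounded, it has the sign of $x$, and $|\varphi|\leq|x|$. By \eqref{virial}, the quantity $J=\int\varphi\imag(\overline uu_x)\,dx$ satisfies
$$
\dot J=2E-2\int\chi^2\Big(\beta|u_x|^2+\frac12|u|^2\imag(\overline uu_x)\Big)-\int\varphi\beta'|u_x|^2-\frac12\int(\beta\varphi'')'|u|^2 .
$$
The integral of $|u|^2/\beta$ over $\supp\chi$ is less than $2\pi$, uniformly in $t$ and $\epsilon$. Lemma \ref{lemma:coercive} gives
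$$
\dot J\leq2E+C\epsilon M-\int\big(c\chi^2+\varphi\beta'\big)|u_x|^2\,dx .
$$
Fix $\epsilon$ so that $C\epsilon M\leq|E|$.

We have $\varphi\beta'\geq0$ everywhere. For $|x|\leq R$, the assumptions give $|\beta'|\geq c|x|$, and so $\varphi\beta'\geq c\varphi^2$. For $|x|\geq R$ we have $\chi^2\geq c_\epsilon\varphi^2$, because $\varphi$ is bounded. Since $J^2\leq M\int\varphi^2|u_x|^2$, we arrive at
$$
\dot J\leq-|E|-c_1J^2
$$
with a constant $c_1>0$. No function satisfies this inequality on an interval longer than $\pi/\sqrt{c_1|E|}$. The lifespan is therefore finite in both directions.
\end{proof}

\end{document}
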